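\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\title{Strong shocks on anti-de Sitter black branes in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the existence of stationary solutions of the vacuum Einstein equations with negative cosmological constant which join two boosted planar black branes related by the Rankine--Hugoniot conditions. They are the gravitational duals of shock waves in a strongly coupled conformal plasma. The metrics have flat conformal boundary and are real analytic across the event horizon. In $d+1$ spacetime dimensions the result covers all upstream Mach numbers between any fixed $M_0>1$ and a constant multiple of $\sqrt d$. Hence a shock of any given Mach number has a profile in every sufficiently large dimension. The stationary equations are of mixed type. We solve them among functions holomorphic in the radial variable, where they become elliptic, and reduce them to a perturbation of a planar system which is controlled uniformly in the Mach number.
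\end{abstract}

\maketitle

\section{Introduction}
This paper deals with shock profiles for the vacuum Einstein equations
\begin{equation}\label{einstein}
\Ric(g)=-\frac1d\,g
\end{equation}
in $d+1$ spacetime dimensions, where the constant $1/d$ only fixes the unit of length. In the AdS/CFT correspondence, the boosted planar black branes solving \eqref{einstein} represent the constant states of a conformal fluid on $d$-dimensional Minkowski space, with sound speed $(d-1)^{-1/2}$. Given a standing shock of this fluid, a \emph{shock profile} is a stationary solution of \eqref{einstein}, with flat conformal boundary and regular across its future event horizon, which tends to the two corresponding black branes upstream and downstream.

The question whether such metrics exist was raised by Khlebnikov, Kruczenski and Michalogiorgakis \cite{KKM1,KKM2}. They treated weak shocks by the derivative expansion of \cite{BHMR}, and they computed the linearized tails of strong shocks, assuming that an exact solution exists. A variational approximation of a strong shock is given in \cite{Shuryak}, and time dependent simulations in \cite{EES}. For $d\to\infty$, formal effective equations for black branes were derived by Emparan, Suzuki and Tanabe \cite{EST}. Their shock solutions were analyzed by Herzog, Spillane and Yarom \cite{HSY}, which is the work closest to ours. Other stationary flows were computed by Figueras and Wiseman \cite{FW}, in a harmonic gauge which penetrates the horizon. All these results on \eqref{einstein} are formal or numerical, and we know of no existence theorem for strong shocks in any dimension.

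Our main result, Theorem \ref{main}, says that for each $M_0>1$ there is $V_0>0$, \emph{independent of $d$}, such that every shock whose upstream velocity satisfies
\begin{equation}\label{range}
\frac{M_0}{\sqrt{d-1}}\le V_-\le V_0
\end{equation}
has a real analytic profile. The range \eqref{range} is nonempty only for large $d$. It contains shocks with Mach number of order $\sqrt d$ and compression ratio of order $d$, far outside the scaling in which the effective equations are derived.

There are two main difficulties. The first, emphasized in \cite{FW}, is that the stationary equations are elliptic near infinity and hyperbolic in an ergoregion, so that a direct iteration loses derivatives. We look for metrics which are holomorphic in the radial variable, in a domain surrounding the horizon, and we choose the domain so that the equations are elliptic on its boundary. Complex radial contours around a horizon are familiar in real-time holography \cite{GCL}; for the analyticity of solutions of linear equations with this change of type, see \cite{GZ}. We also add multiples of the gauge conditions to the equations, as in the constraint damping method \cite{GCHM}. With our choice, the linearized system and the propagation system for the gauge are both triangular. The second difficulty is that a very strong shock has widely different length scales upstream and downstream. We handle it with weights adapted to the local scale.

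In Section \ref{sec:profile} we recall the jump conditions, fix the gauge and derive the effective system. Section \ref{sec:ode} treats the heteroclinic orbit of that system and its persistence under forcing. Section \ref{sec:linear} contains the linear theory, and the profiles are constructed in Section \ref{sec:existence}.

\section{Profile equation}\label{sec:profile}

\subsection{Shocks and black branes}
A conformal fluid with pressure $m>0$, moving along the $X$ axis with velocity $V=\tanh c$, has stress tensor $m(\eta^{\mu\nu}+d\,\beta^\mu\beta^\nu)$, where $(\beta^T,\beta^X)=(\cosh c,\sinh c)$. The Rankine--Hugoniot conditions for a standing shock require that
\begin{equation}\label{fluxes}
\frac{mV}{1-V^2}\qquad\text{and}\qquad \frac{m\,(1+(d-1)V^2)}{1-V^2}
\end{equation}
take the same values on both sides. The Lax condition is $V_->(d-1)^{-1/2}$. The only nontrivial solution is then
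\begin{equation}\label{RH}
V_+=\frac{1}{(d-1)V_-},\qquad \frac{m_+}{m_-}=\frac{(d-1)^2V_-^2-1}{(d-1)(1-V_-^2)}.
\end{equation}
The Mach number is $M=V_-\sqrt{d-1}$, and $m_+/m_-\ge M^2$.

We use a time coordinate $T$, a radial coordinate $t$, and $(X,y)\in\R\times\R^{d-2}$. Put $z=e^{-t/d}$. All our metrics have the form
\begin{equation}\label{ansatz}
g=\bar g+z^{-2}|dy|^2,
\end{equation}
where $\bar g$ is a metric in $(T,t,X)$ with coefficients depending on $(t,X)$. The unknown is the matrix $G$ of components of $\bar g^{-1}$ in the coframe $\theta^T=dT/z$, $\theta^t=dt$, $\theta^X=dX/z$. Anti-de Sitter space is $G=\eta=\operatorname{diag}(-1,1,1)$.

Let $\rho=me^{-t}$ and $F=1-\rho$. The static black brane is
\[
F^{-1}dt^2+z^{-2}(-F\,dT_s^2+dX^2+|dy|^2).
\]
We define $T$ by $dT=dT_s+m^{-1/d}\rho F^{-1}dt$ and then boost in $(T,X)$. This gives $G=G_*(\rho,c)$, where, for $\mu,\nu\in\{T,X\}$,
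\begin{equation}\label{brane}
G_*^{tt}=F,\qquad G_*^{t\mu}=\rho^{1-1/d}\beta^\mu,\qquad
G_*^{\mu\nu}=\eta^{\mu\nu}-\frac{\rho-\rho^{2-2/d}}{1-\rho}\,\beta^\mu\beta^\nu .
\end{equation}
This matrix is analytic across the horizon $\rho=1$ and has determinant $-1$. Thus $|\det g|^{1/2}=e^t$, and one reads off $\Box T=\Box X=0$ and $\Box t=1$.

\subsection{The reduced Einstein equations}
For a metric \eqref{ansatz} and $x^a\in\{T,t,X\}$, set $\Gamma^a=\Box x^a-\delta^a_t$ and $E=\Ric+g/d$. Bochner's formula gives
\begin{equation}\label{bochner}
\begin{split}
B^{ab}&:=\Box g^{ab}-2\langle\nabla^2x^a,\nabla^2x^b\rangle+\tfrac2d\,g^{ab}\\
&=2E^{ab}+\langle\nabla x^a,\nabla\Gamma^b\rangle+\langle\nabla x^b,\nabla\Gamma^a\rangle ,
\end{split}
\end{equation}
where $g^{ab}$ and $\Gamma^a$ are treated as scalar functions. Since $g$ is a warped product, $E$ has no mixed components, and
\begin{equation}\label{fiber}
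E=-d^{-1}\Gamma^t g\quad\text{on the $y$ directions.}
\end{equation}

Unless stated otherwise, the indices of $G$, $B$ and $\Gamma$ now refer to the coframe $\theta^n=\theta^T+\theta^t$, $\theta^t$, $\theta^X$. For instance, $\Gamma^n=z^{-1}\Box T+\Box t-1$. Given a function $P(X)$, we put $m=e^P$ and $\rho=e^{P-t}$, and we define the symmetric matrix $\cE=\cE(G)$ by
\begin{equation}\label{reduced}
\cE^{ab}=B^{ab}\quad(a,b\in\{n,X\}),\qquad
\cE^{ta}=B^{ta}+\rho\,\Gamma^a\quad(a\in\{n,t,X\}).
\end{equation}
The profile equation is $\cE=0$. It holds for $G=\eta$, and for $G=G_*$ when $P$ and $c$ are constant.

For $f=f(t,X)$, the Hessian equals $d^{-1}\langle\nabla t,\nabla f\rangle g$ on the $y$ directions, and $\Box f=\Box_{\bar g}f+(1-2/d)\langle\nabla t,\nabla f\rangle$. Moreover $z$ enters \eqref{reduced} only through $D=(\partial_t,z\partial_X)$ and through $\partial_t\log z=-1/d$. Hence $\cE$ is a polynomial in
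\[
1/d,\quad \rho,\quad G,\quad (\det G)^{-1},\quad DG,\quad D^2G,
\]
with at most two derivatives in each monomial.

Let $\cE_\infty$ be obtained by setting $1/d=0$ and $z=1$. It is computed from the three-dimensional metric with inverse $G$, in the coordinates $(x^n,t,X)$, $x^n=T+t$. Write $H^a$ for the Hessian of $x^a$ and $\nabla^a=G^{at}\partial_t+G^{aX}\partial_X$. Then
\begin{equation}\label{limit}
\begin{gathered}
B^{ab}=\Box G^{ab}-2\langle H^a,H^b\rangle,\\
H^a(\nabla x^b,\nabla x^c)=\tfrac12\big(\nabla^bG^{ac}+\nabla^cG^{ab}-\nabla^aG^{bc}\big),\\
\Gamma^a=\tr H^a+G^{at}-\delta^a_n-\delta^a_t,\\
\Box f=G^{ab}\partial_a\partial_bf+(1+\Gamma^t)f_t+\Gamma^Xf_X .
\end{gathered}
\end{equation}

For $d=\infty$ and $c=0$, the matrix \eqref{brane} becomes $G_\circ$, whose nonzero entries are $G_\circ^{nt}=G_\circ^{XX}=1$ and $G_\circ^{tt}=F$. This is the two-dimensional string black hole times a line, as found in \cite{EGT}. Let
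\[
A_0=F\partial_t^2+\partial_t+\partial_X^2,\quad A_1=A_0+\rho\,\partial_t,\quad A_2=A_1+\rho,\quad A_3=A_0+\rho .
\]

\begin{lemma}\label{lem:L}
For constant $P$, the linearization $L$ of $\cE_\infty$ at $G_\circ$ is
\begin{align*}
(Lw)^{XX}&=A_0w^{XX},\\
(Lw)^{nn}&=A_1w^{nn},\\
(Lw)^{nX}&=A_1w^{nX}-\tfrac12\rho\,w^{nn}_X,\\
(Lw)^{nt}&=A_2w^{nt}+\rho\big(w^{nX}_X-\tfrac12w^{XX}_t-\tfrac12Fw^{nn}_t-\tfrac12\rho\,w^{nn}\big),\\
(Lw)^{tX}&=A_3w^{tX}+\tfrac12\rho\,w^{XX}_X,\\
(Lw)^{tt}&=A_3w^{tt}+2\rho\,w^{tX}_X-\rho Fw^{XX}_t .
\end{align*}
\end{lemma}

\begin{proof}
Let $G=G_\circ+w$, and put $Z^n=-\frac\rho2(dx^n)^2$, $Z^t=\frac\rho2(\bar g-dX^2)$, $Z^X=0$. By \eqref{limit}, $H^a=Z^a$ when $w=0$. Therefore, to first order in $w$,
\[
\langle H^a,H^b\rangle=\langle H^a,Z^b\rangle+\langle Z^a,H^b\rangle-\langle Z^a,Z^b\rangle .
\]
Write $H^a(b,c)=H^a(\nabla x^b,\nabla x^c)$. We have
\[
\langle H^a,Z^n\rangle=-\tfrac\rho2H^a(n,n),\qquad \langle H^a,Z^t\rangle=\tfrac\rho2\big(\tr H^a-H^a(X,X)\big).
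\]
To first order, $|Z^n|^2=0$, $\langle Z^n,Z^t\rangle=-\frac14\rho^2w^{nn}$, $|Z^t|^2=\frac12\rho^2$, and \eqref{limit} gives
\[
\begin{array}{c|c|c|c}
a&H^a(n,n)&H^a(X,X)&\tr H^a\\ \hline
n&\frac12w^{nn}_t&w^{nX}_X-\frac12w^{XX}_t&\Gamma^n-w^{nt}\\
X&w^{nX}_t-\frac12w^{nn}_X&\frac12w^{XX}_X&\Gamma^X-w^{tX}\\
t&w^{nt}_t-\frac12Fw^{nn}_t&w^{tX}_X-\frac12Fw^{XX}_t&\rho+\Gamma^t-w^{tt}
\end{array}
\]
Finally $\Box G^{ab}=A_0w^{ab}$, except that $\Box G^{tt}=\rho^2+(A_0-\rho)w^{tt}+\rho\Gamma^t$. Adding up, each $B^{ta}$ contains the term $-\rho\Gamma^a$, which is cancelled in \eqref{reduced}. The remaining terms are those stated.
\end{proof}

\subsection{Long waves}
Now let $P$ and $c$ depend on $X$ in \eqref{brane}. Write $q=mc$ and $'=d/dX$. We say that $c$ and $P'$ have order one, and that each further $X$-derivative raises the order by one.

\begin{lemma}\label{lem:long}
\textup{(a)} Every term of $\cE(G_*)$ contains a derivative of $P$ or $c$. For $d=\infty$, the component $\cE_\infty^{nX}(G_*)$ has order at least three. Up to terms of order at least four, the components $XX$, $nn$, $nt$ vanish, and
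\[
\cE^{tt}_\infty(G_*)=\frac{-\rho\,m''+2\rho^2q'}{m},\qquad
\cE^{tX}_\infty(G_*)=\frac{\rho\,q''-2\rho^2(q^2/m)'}{m}.
\]

\textup{(b)} If $G^{nn}=G^{nX}=0$, $G^{nt}=G^{XX}=1$ and $G^{tX}=\rho c$, then $\cE_\infty^{XX}$ and $\cE_\infty^{tX}$ do not depend on the function $G^{tt}$.

\textup{(c)} For finite $d$ and $c\equiv0$, we have $\cE^{tX}(G_*)=-z\rho P'/d$.
\end{lemma}

\begin{proof}
We start with (b). Put $A=G^{tt}$ and $U=\rho c$, so that $U_t=-U$. Consider the covectors $N=dx^n$, $S=dX$ and $\ell=dt-U\,dX-\frac12(A-U^2)dx^n$. Their only nonzero inner products are $\langle N,\ell\rangle=\langle S,S\rangle=1$. Hence $\tr H=2H_{N\ell}+H_{SS}$, and
\begin{multline*}
\langle H,\tilde H\rangle=H_{NN}\tilde H_{\ell\ell}+H_{\ell\ell}\tilde H_{NN}+2H_{N\ell}\tilde H_{N\ell}\\
+2H_{NS}\tilde H_{\ell S}+2H_{\ell S}\tilde H_{NS}+H_{SS}\tilde H_{SS}.
\end{multline*}
By \eqref{limit}, all $H^a_{NN}$ vanish, so the $\ell\ell$ components are not needed. The other nonzero components are
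\begin{gather*}
H^X_{N\ell}=H^t_{NS}=-H^n_{\ell S}=\tfrac12U_t,\quad H^t_{N\ell}=\tfrac12(A_t-UU_t),\quad H^t_{SS}=UU_t+U_X,\\
H^t_{\ell S}=\tfrac12(UA_t+A_X)-U(UU_t+U_X)-\tfrac14(A-U^2)U_t .
\end{gather*}
It follows that $\Gamma^n=\Gamma^X=0$, $\Gamma^t=A_t+A-1+U_X$, and
\begin{equation}\label{family}
\cE_\infty^{nn}=\cE_\infty^{nX}=0,\quad \cE_\infty^{nt}=-\cE_\infty^{XX}=U^2,\quad
\cE_\infty^{tX}=U_{XX}-3UU_X+U^3 .
\end{equation}
This proves (b).

The first claim in (a) holds because constant $P,c$ give exact solutions. So we only need to follow terms containing an $X$-derivative. For the family in (b) with $A=F$, these terms in $\cE_\infty^{tt}$ are, through order three,
\[
2UA_{tX}+A_{XX}+2\rho U_X-2U_tA_X=-\rho_{XX}+2\rho U_X .
\]
Up to $O(c^3)$, the matrix $G_*$ differs from this family by
\[
G^{nt}=1+b,\qquad G^{XX}=1+\gamma,\qquad b=\tfrac12\rho c^2,\quad\gamma=-\rho c^2 .
\]
The new terms with an $X$-derivative have order at least three. By the symmetry $(X,c)\to(-X,-c)$, odd orders occur only in the components $nX$ and $tX$. It remains to find the new terms of order three in $\cE^{tX}_\infty$. They are linear in $(b,\gamma)$ and do not involve $U$.

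We therefore set $U=0$ and use $N=dx^n/(1+b)$, $S=dX/\sqrt{1+\gamma}$, $\ell=dt-\frac12FN$. For $b=\gamma=0$, the nonzero components of $H^t$ and $H^X$ are $H^t_{N\ell}=\frac12\rho$ and $H^X_{\ell\ell}=-H^t_{\ell S}=\frac12\rho_X$. To first order in $(b,\gamma)$,
\[
H^t_{NN}=b_t,\quad H^X_{N\ell}=-\tfrac12b_X,\quad H^X_{NS}=\tfrac12\gamma_t,\quad \Gamma^X=-b_X+\tfrac12\gamma_X .
\]
The new terms are thus $\rho_X(\gamma_t-b_t)+\frac12\rho\gamma_X$. Together with \eqref{family} they give
\[
U_{XX}-3UU_X+\tfrac32\rho\rho_Xc^2-\tfrac12\rho(\rho c^2)_X=U_{XX}-2\rho(\rho c^2)_X ,
\]
which completes (a).

For (c) we use coordinate components, with $i,j\in\{T,t\}$. The metric is block diagonal, $\det(g^{ij})=-z^2$ does not depend on $X$, and $\Gamma^X=0$. We have $\nabla^2X(\nabla X,\nabla X)=0$ and
\begin{gather*}
(\nabla^2t)_{ij}=\Big(\frac\rho2+\frac Fd\Big)g_{ij}-\frac1d\,\delta^t_i\delta^t_j,\qquad
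\nabla^2t(\nabla x^i,\nabla X)=\tfrac12z^2\partial_Xg^{it},\\
\nabla^2X(\nabla x^i,\nabla x^j)=-\tfrac12z^2\partial_Xg^{ij},\qquad
\nabla^2X(\nabla x^i,\nabla X)=-z^2g^{it}/d .
\end{gather*}
Since $g_{ij}\partial_Xg^{ij}=0$, we get $\langle\nabla^2t,\nabla^2X\rangle=(\frac12-1)z^2F_X/d=z^2\rho_X/(2d)$. Multiplication by $-2/z$ gives the frame component.
\end{proof}

Let us integrate the expressions in (a) and (c) over $t\in(P,\infty)$, with $z$ replaced by $1$. The integrals of $\rho$ and $\rho^2$ are $1$ and $\frac12$. The $tt$ component gives $J'/m$ and the $tX$ component gives $-\Pi'/m$, where
\begin{equation}\label{JPi}
J=q-m',\qquad \Pi=\frac md+\frac{q^2}{m}-q' .
\end{equation}
The equations $J'=\Pi'=0$ are the stationary effective equations of \cite{EST,HSY}.

\section{Profiles for the effective system}\label{sec:ode}
Let $\delta\in(0,1]$ be the upstream rapidity. We put
\[
x=\delta X,\qquad c=\delta u,\qquad J=\delta j,\qquad \Pi=\delta^2h,\qquad \nu=\frac1{d\,\delta^2},
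\]
and we denote $d/dx$ by a dot. Then \eqref{JPi} is equivalent to
\begin{equation}\label{ode}
\dot P=u-je^{-P},\qquad \dot u=\nu+(ju-h)e^{-P}.
\end{equation}
We fix $\nu_0<1$ and assume $0<\nu\le\nu_0$. From now on, unless stated otherwise, \emph{constants depend only on $\nu_0$}.

\subsection{The heteroclinic orbit}
Take $j=1$ and $h=1+\nu$. In the variables $v=e^{-P}$ and $p=\dot P$, the system \eqref{ode} reads
\begin{equation}\label{planar}
\dot v=-pv,\qquad \dot p=2vp-f(v),\qquad f(v)=(1-v)(v-\nu).
\end{equation}
Since $\Pi=m/d+J^2/m-2m(J/m)'-m(\log m)''$ for constant $J$, this is a profile equation of viscous quantum hydrodynamics. Large shocks for such models are studied in \cite{LMZ,LZ}. For one of the bounds below we use the technique of \cite{LMZ}, which confines the orbit by the homoclinic loop of the system without friction.

\begin{lemma}\label{lem:orbit}
System \eqref{planar} has an orbit with $p>0$ going from $(1,0)$ to $(\nu,0)$. Along it, $\kappa=f(v)/p$ satisfies
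\begin{equation}\label{kappa}
\kappa>v,\qquad \tfrac12\sqrt v\le\kappa\le2\sqrt v .
\end{equation}
\end{lemma}

\begin{proof}
The point $(\nu,0)$ is a saddle with eigenvalues $\nu\pm\sqrt\nu$. Take the branch of its stable manifold with $v>\nu$. On it $\kappa\to\nu+\sqrt\nu$ as $x\to+\infty$. So for large $x$ it lies in the region $\nu<v<1$, $0<p<f(v)/v$. This region is backward invariant, because $\dot p<0$ on $p=0$ and $\frac{d}{dx}(vp-f)=\nu p>0$ on $vp=f$. As $v$ is monotone, the orbit tends to $(1,0)$ at $-\infty$. In particular $\kappa>v$.

The energy $\mathcal H=\frac12p^2-\int_\nu^vs^{-1}f(s)\,ds$ satisfies $\dot{\mathcal H}=2vp^2$ and vanishes at $+\infty$. Hence $\mathcal H<0$, and $p^2\le2(v-\nu)^2/v$. This means $\kappa\ge(1-v)\sqrt{v/2}$, which gives the lower bound for $v\le\frac14$. For $v\ge\frac14$ it follows from $\kappa>v$.

Finally,
\begin{equation}\label{riccati}
\dot\kappa=(\kappa-v)^2-v(1+\nu-v).
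\end{equation}
If $\kappa>v+\sqrt v$ at some point, then $\kappa$ increases from there on, since $v$ decreases. This contradicts $\kappa\to\nu+\sqrt\nu$.
\end{proof}

In the rest of the paper, $v,p,\kappa$ refer to this orbit, normalized by $v(0)=(1+\nu)/2$. We put $P_0=-\log v$ and $u_0=p+v$, and we introduce the weights
\[
\lambda=\sqrt v,\qquad \omega=(1-v)(1-\nu/v).
\]
Here $\lambda^{-1}$ is the local length scale, while $\omega$ decays exponentially at both ends. By \eqref{kappa},
\begin{equation}\label{weights}
\tfrac12\lambda\omega\le p\le2\lambda\omega,\qquad 0<u_0\le3\lambda,\qquad
\Big|\frac{\dot\omega}{\omega}\Big|=\frac v\kappa\Big|v-\frac\nu v\Big|\le2\lambda .
\end{equation}
By \eqref{planar} and \eqref{riccati}, the derivatives of $\lambda$, $\nu/v$, $\kappa/\lambda$, $\log\lambda$ and $\log\omega$ are smooth functions of $(\lambda,\nu/v,\kappa/\lambda)\in[0,1]^2\times[\frac12,2]$. So all derivatives of these five functions are uniformly bounded.

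\subsection{Persistence under forcing}
We now couple \eqref{ode} with
\begin{equation}\label{forced}
\frac{dj}{dx}=e^Pr_1,\qquad \frac{dh}{dx}=e^Pr_2,\qquad j(-\infty)=1,\quad h(-\infty)=1+\nu .
\end{equation}
The forcing $r=(r_1,r_2)$ may be complex. For a function $a(x)$, let $|a|_\delta$ be the $C^{1,1/2}(\R)$ norm of $X\mapsto a(\delta X)$. Set
\[
\|r\|=|\lambda^{-3}\omega^{-\sigma}r_1|_\delta+|\lambda^{-4}\omega^{-\sigma}r_2|_\delta .
\]

\begin{lemma}\label{lem:forced}
There are $\sigma\in(0,1)$ and $r_0>0$ such that, for $\|r\|<r_0$, the system \eqref{ode}, \eqref{forced} has a solution with $(P,u)(-\infty)=(0,1)$ and
\begin{gather}
|P-P_0|+\lambda^{-1}|u-u_0|\le C\|r\|\le1,\label{close}\\
\Big|\frac u\lambda\Big|_\delta+\Big|\frac{\dot P}{\lambda\omega^\sigma}\Big|_\delta
+\Big|\frac{\ddot P}{\lambda^2\omega^\sigma}\Big|_\delta
+\Big|\frac{\dot u}{\lambda^2\omega^\sigma}\Big|_\delta
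+\Big|\frac{\ddot u}{\lambda^3\omega^\sigma}\Big|_\delta\le C .\label{admissible}
\end{gather}
The solution is holomorphic in $r$ for these norms, and it is real for real $r$.
\end{lemma}

\begin{proof}
\emph{The linear problem.} For $\varphi=P-P_0$ and $\psi=u-u_0$ we write
\begin{equation}\label{linode}
\dot\varphi=\psi+v\varphi+a_1,\qquad \dot\psi=v\psi+(1+\nu-u_0)v\varphi+a_2 .
\end{equation}
Suppose first that $a_1,a_2$ are given, with $|a_1|\le\lambda$ and $|a_2|\le\lambda^2$. Put $\chi=\psi+(\kappa-v)\varphi$. By \eqref{riccati} and $\dot p/p=2v-\kappa$, the system becomes
\[
\dot\chi=\kappa\chi+a_2+(\kappa-v)a_1,\qquad \dot\varphi=(\dot p/p)\varphi+\chi+a_1 .
\]
The source in the first equation is at most $6\kappa\lambda$, and $\lambda$ decreases. Integration from $+\infty$ gives a solution with $|\chi|\le6\lambda$. We then take $\varphi=p\int_0^x(\chi+a_1)/p$. Using $dx=-dv/(pv)$ and \eqref{weights}, and regarding $\omega$ as a function of $v$, we find
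\[
|\varphi|\le C\sqrt v\,\omega(v)\,\Big|\int_v^{v(0)}s^{-3/2}\omega(s)^{-2}\,ds\Big| .
\]
For $v\ge v(0)$, the weight $\omega$ is comparable to $1-v$, so the right side is bounded. For $v\le v(0)$, it is comparable to $(v-\nu)/v$, and
\[
\int_v^\infty\frac{\sqrt s\,ds}{(s-\nu)^2}\le\sqrt{\frac v{v-\nu}}\int_v^\infty\frac{ds}{(s-\nu)^{3/2}}=\frac{2\sqrt v}{v-\nu}.
\]
Thus \eqref{linode} has a linear solution operator with $\mathcal N:=\sup(|\varphi|+|\psi|/\lambda)\le C$.

\emph{The nonlinear problem.} For any fixed $\sigma\in(0,1)$,
\[
\int_\R\lambda^2\omega^\sigma\,dx\le2\int_\nu^1v^{-1/2}\omega^{\sigma-1}\,dv\le C_\sigma .
\]
If $\mathcal N\le1$, then \eqref{forced} and the monotonicity of $\lambda$ give
\[
\lambda|j-1|+|h-1-\nu|\le C_\sigma\|r\| .
\]
Hence \eqref{ode} has the form \eqref{linode}, with $a_1,a_2$ holomorphic in $(\varphi,\psi,r)$ and
\[
|a_1|/\lambda+|a_2|/\lambda^2\le C_\sigma(\|r\|+\mathcal N^2).
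\]
The Cauchy estimates and the contraction principle give a solution satisfying \eqref{close}, holomorphic in $r$. By \eqref{ode}, $|\dot P|\le C\lambda$ and $|\dot u|\le C\lambda^2$.

\emph{Decay.} Differentiating \eqref{ode}, we get
\begin{equation}\label{diffode}
\begin{split}
\ddot P&=je^{-P}\dot P+\dot u-r_1,\\
\ddot u&=(h-ju)e^{-P}\dot P+je^{-P}\dot u+ur_1-r_2 .
\end{split}
\end{equation}
For small $\omega_0$, the set $\{\omega\le\omega_0\}$ consists of two half-lines. On the left one we regard \eqref{diffode} as a linear system for $(\dot P,\dot u)$. On the right one we regard it as a linear system for $(\dot P/\sqrt\nu,\dot u/\nu)$ in the variable $\sqrt\nu\,x$. In both cases the unknown is bounded and the source is $O(\omega^\sigma)$. Up to errors of size $C\omega_0+C_\sigma\|r\|$, the two matrices are
\[
\begin{pmatrix}1&1\\ \nu&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}\sqrt\nu&1\\1&\sqrt\nu\end{pmatrix}.
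\]
For $0\le\nu\le\nu_0$ they form a compact family of hyperbolic matrices. Exponential dichotomies on a half-line persist under uniformly small perturbations \cite[Chapter 4]{Coppel}. So, for small $\omega_0$ and $r_0$, both systems have dichotomies with uniform constants, and with a rate $\alpha>0$ which does not depend on $\sigma$. In the variables used, the derivative of $\log\omega$ is at most $4$ in modulus. We fix $\sigma=\min(\alpha/8,1/2)$, and then $r_0$. Variation of constants gives
\[
|\dot P|\le C\lambda\omega^\sigma,\qquad|\dot u|\le C\lambda^2\omega^\sigma
\]
on both half-lines. Between them these bounds are already known. In particular $(P,u)$ has limits at $\pm\infty$. The limit at $-\infty$ is an equilibrium of the unforced system close to $(0,1)$, so it equals $(0,1)$.

Finally, consider the bounded functions
\[
je^{-P}/\lambda,\quad he^{-P}/\lambda^2,\quad u/\lambda,\quad \dot P/(\lambda\omega^\sigma),\quad \dot u/(\lambda^2\omega^\sigma).
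\]
By \eqref{forced} and \eqref{diffode}, their derivatives are polynomials in these functions and in the two normalized components of $r$. The coefficients are bounded with all derivatives. The same holds for $\ddot P/(\lambda^2\omega^\sigma)$ and $\ddot u/(\lambda^3\omega^\sigma)$. This gives \eqref{admissible}. Holomorphy in these norms follows from the uniform bound and Cauchy's formula.
\end{proof}

\section{Linearization about the black brane}\label{sec:linear}

\subsection{Spaces of holomorphic functions}
We use the variables $(\tau,X)$, where $\tau=t-P(X)$ and $\rho=e^{-\tau}$, and we let $\tau$ be complex:
\[
\Omega=\{\tau:\ |1-e^{-\tau}|<1,\ |\Im\tau|<\pi/2\}.
\]
This domain contains the half-line $(-\log2,\infty)$ and the closed disc $|\tau|\le\frac12$. Its boundary is parametrized by $\rho=2/(1+i\sinh\xi)$, $\xi\in\R$. Along it $(d\tau/d\xi)^2=F$ and $|F|=1$. So $\xi$ is arclength, and
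\begin{equation}\label{contour}
F\partial_\tau^2+\partial_\tau=\partial_\xi^2+\tanh\xi\,\partial_\xi\qquad\text{on }\partial\Omega .
\end{equation}

Put $\zeta=\rho^{1/d}$. Let $\cC^k$ be the space of bounded continuous functions $f$ on $\overline\Omega\times\R$, holomorphic in $\tau$, with finite norm
\[
\sup_{\xi_0,X_0}\big\|(s,Y)\mapsto f\big(\tau(\xi_0+s),\,X_0+|\zeta(\tau(\xi_0))|\,Y\big)\big\|_{C^{k,1/2}([-1,1]^2)} .
\]
Let $\cX^k=\rho^{3/4}\cC^k$. We only need $k\le3$. The following facts hold uniformly for large $d$.

The space $\cC^k$ is a Banach algebra, and it contains the functions of $X$ of class $C^{k,1/2}(\R)$. Apply the maximum principle in $\tau$ to powers of $\zeta$ times difference quotients in $X$. It shows that the bounds on $(\zeta\partial_X)^if$, and on their H\"older quotients in $X$, extend from $\partial\Omega$ to $\overline\Omega$. Together with the boundary regularity of holomorphic functions, this shows that $\partial_\tau$ and $\zeta\partial_X$ are bounded from $\cC^{k+1}$ to $\cC^k$. It also shows that
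\[
\pi f=\int_0^\infty f(\tau,\cdot)\,d\tau
\]
is bounded from $\rho^{1/2}\cC^k$ to $C^{k,1/2}(\R)$. As $\pi\rho=1$, the operator $Qf=f-\rho\,\pi f$ is a projection onto $\ker\pi$. Finally $\rho^{1/8}(\zeta^i-1)=O(1/d)$ in $\cC^k$ for $|i|\le2$.

From now on, $A_0,\dots,A_3$ and $L$ denote the operators of Lemma \ref{lem:L} with $(\partial_t,\partial_X)$ replaced by $(\partial_\tau,\zeta\partial_X)$. Note that $A_3f=\partial_\tau\big(F(f_\tau+f)\big)+\zeta^2f_{XX}$ and that $F=0$ at $\tau=0$. Therefore
\begin{equation}\label{piA}
\pi f=0\quad\Longrightarrow\quad \pi A_3f=\pi\big((1-\zeta^{-2})\,\zeta^2f_{XX}\big).
\end{equation}
The $C^{k,1/2}$ norm of the right side is at most $Cd^{-1}\|f\|_{\cX^{k+2}}$.

\subsection{Invertibility}

\begin{lemma}\label{lem:scalar}
Let $k\in\{0,1\}$ and let $d$ be large. Then $A_0,A_1,A_2$ are isomorphisms from $\cX^{k+2}$ to $\cX^k$, and $QA_3$ is an isomorphism from $\cX^{k+2}\cap\ker\pi$ to $\cX^k\cap\ker\pi$. The inverses are bounded uniformly in $d$.
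\end{lemma}

\begin{proof}
Let $A$ be one of the four operators. For $A_3$ we always assume $\pi f=0$.

\emph{Uniqueness for $\zeta=1$.} Let $Af=0$, with $f$ holomorphic in $\tau$ and $f,f_\tau=O(|\rho|^{3/4})$. First let $A\ne A_3$. On the real half-plane $\tau\ge0$, the function $\bar f=\rho^{2/3}\cosh(X/3)$ satisfies $A\bar f\le-\frac19\bar f$, and $f/\bar f\to0$ at infinity. Suppose that $\Re f/\bar f$ has a positive maximum $\mu$. At a maximum point $A(\Re f-\mu\bar f)\le0$. This is also true if the point lies on $\tau=0$, because there $F=0$ and the coefficient of $\partial_\tau$ is positive. But $A(\Re f-\mu\bar f)=-\mu A\bar f>0$. The same argument applies to $-f$ and $\pm if$. So $f=0$ for $\tau\ge0$, and hence on $\Omega\times\R$.

For $A_3$ we use the identity $(\partial_\tau+1)A_3=A_1(\partial_\tau+1)$. It gives $f_\tau+f=0$, so $f=\rho\,\pi f=0$.

\emph{A priori estimate.} We claim that $\|f\|_{\cX^{k+2}}\le C\|Af\|_{\cX^k}$ for large $d$. By \eqref{piA}, the same bound then holds for $QA_3$. If the claim fails, there are $d_l\to\infty$ and $f_l$ of norm one with $Af_l\to0$. By \eqref{contour}, the principal part of $A$ on $\partial\Omega\times\R$ is $\partial_\xi^2+\zeta^2\partial_X^2$, and $|\arg\zeta|\le2/d$. The interior Schauder estimate on $\partial\Omega\times\R$ shows that $|\rho^{-3/4}f_l|$ is bounded below at some boundary points. After a translation these points are $(\xi_l,0)$.

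If $\xi_l$ is bounded, a subsequence of $f_l$ converges to a nonzero solution with $\zeta=1$. The condition $\pi f=0$ passes to the limit. This contradicts the first step.

If $|\xi_l|\to\infty$, we use the variables $s=|\xi|-|\xi_l|$ and $Y=X/|\zeta(\tau(\xi_l))|$. A subsequence of $\rho^{-3/4}f_l$ converges to a nonzero bounded solution of
\[
\phi_{ss}-\tfrac12\phi_s+\phi_{YY}-\tfrac3{16}\phi=0\qquad\text{on }\R^2 .
\]
The maximum principle excludes this.

\emph{Surjectivity.} Fix $d$ and a real frequency $\varkappa$. On functions $e^{i\varkappa X}f(\tau)$, the operator $A$ is an ordinary differential operator. Its only singular point in $\overline\Omega$ is $\tau=0$, with exponents $0,0$ or $0,-1$. Thus, for any source in $\cX^k$, the holomorphic solutions form an affine line. As $\Re\tau\to\infty$, the operator differs from $\partial_\tau^2+\partial_\tau$ by terms with exponentially decaying coefficients. Near infinity there are therefore a particular solution of size $O(|\rho|^{3/4})$ and homogeneous solutions asymptotic to $1$ and to $\rho$. So membership in $\cX^{k+2}$ is one linear condition, and $A$ has index zero at each frequency. The same holds for $QA_3$ on $\ker\pi$. By the a priori estimate, these operators are bijective.

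Hence we can solve the equation when the source is a trigonometric polynomial in $X$. A general source is a locally uniform limit of such polynomials with bounded norms: cut off in $X$, periodize, and take Fej\'er means. These operations preserve $\ker\pi$. The a priori estimate and the Arzel\`a--Ascoli theorem complete the proof.
\end{proof}

We will need weights in $X$. Put
\[
\Lambda(X)=\delta\,\lambda(\delta X),\qquad \varpi(X)=\omega(\delta X)^\sigma ,\qquad\text{so that}\qquad \frac1d\le\Lambda^2\le\delta^2 .
\]
We write $f=O_k(W)$ if $f/W$ is bounded in $\cX^k$. For $W=\Lambda^i\varpi$, $i\le4$, all derivatives of $\log W$ are $O(\delta)$. Conjugation by $W$ commutes with $Q$, and it changes each $A_i$ by $O(\delta)$ in operator norm. So, for small $\delta$, Lemma \ref{lem:scalar} also holds in the spaces $W\cX^k$.

\subsection{Propagation of the gauge conditions}

\begin{lemma}\label{lem:gauge}
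Let $\cE(G)=0$, with $P$ real and $G$ real for real $\tau$. Assume that $1/d$, $\|G-G_\circ\|_{\cX^3}$, $\|P'\|_{C^{2,1/2}}$ and $\sup|P|/d$ are smaller than a suitable absolute constant. Then $\Gamma=0$, and $g$ solves \eqref{einstein}.
\end{lemma}

\begin{proof}
In the variables $(\tau,X)$ we have
\begin{equation}\label{D}
D=\big(\partial_\tau,\ e^{-P/d}\zeta\,(\partial_X-P'\partial_\tau)\big).
\end{equation}
Since $\Gamma$ is of first order and vanishes for $G=\eta$, it belongs to $\cX^2$. By \eqref{bochner}--\eqref{reduced}, the tensor $S=-2E$ is linear in $\Gamma$ and $D\Gamma$. The Bianchi identity reads
\[
\operatorname{div}\big(S(\nabla x^b,\cdot)\big)-\langle S,\nabla^2x^b\rangle-\tfrac12\langle\nabla x^b,\nabla\tr S\rangle=0 .
\]
In frame components it is a homogeneous second order system for $\Gamma$, with coefficients of the same type as those of $\cE$.

We compute this system for $d=\infty$, $G=G_\circ$ and constant $P$. Then
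\begin{gather*}
S^{nn}=2\Gamma^n_t,\qquad S^{nX}=\Gamma^X_t+\Gamma^n_X,\qquad S^{XX}=2\Gamma^X_X,\\
S^{nt}=\Gamma^t_t+F\Gamma^n_t+\rho\Gamma^n,\quad S^{tX}=F\Gamma^X_t+\Gamma^t_X+\rho\Gamma^X,\quad S^{tt}=2F\Gamma^t_t+\rho\Gamma^t .
\end{gather*}
The $y$ directions contribute $2\Gamma^t$ to the trace, so $\frac12\tr S=\Gamma^t_t+\Gamma^t+\rho\Gamma^n+\Gamma^X_X$. The divergence is $(\partial_t+1)S^{bt}+\partial_XS^{bX}$, and the Hessians are the tensors $Z^b$ in the proof of Lemma \ref{lem:L}. For $b=n,X,t$ we obtain
\begin{gather*}
A_2\Gamma^n=0,\qquad A_1\Gamma^X-\rho\,\Gamma^n_X=0,\\
A_1\Gamma^t+\rho\,\Gamma^X_X-\rho^2\Gamma^n-F(\rho\Gamma^n)_t=0 .
\end{gather*}
This system is triangular. With the derivatives $(\partial_\tau,\zeta\partial_X)$, it is uniformly invertible from $\cX^2$ to $\cX^0$ by Lemma \ref{lem:scalar}. By the hypotheses and \eqref{D}, the true system differs from it by an operator of small norm. Hence $\Gamma=0$, and then $E=0$.
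\end{proof}

\section{Existence of shock profiles}\label{sec:existence}

\subsection{Reduction to the effective system}
Let $\|r\|<r_0$, and let $(P,u)$ be given by Lemma \ref{lem:forced}. We regard $P$ and $c=\delta u$ as functions of $X$, and we look for $G=G_*(\rho,c)+w$. On symmetric matrices, $Q$ acts on the components $tt$ and $tX$ and leaves the others unchanged. For complex $r$, the operator $\cE$ is defined by means of \eqref{D}.

\begin{lemma}\label{lem:reduction}
For small $\delta$ there is $w=Qw=O_3(\Lambda^2\varpi)$ such that $Q\cE(G_*+w)=0$. Moreover
\begin{equation}\label{bif}
\pi\cE^{tt}(G_*+w)=\delta^2(r_1-R_1),\qquad \pi\cE^{tX}(G_*+w)=-\delta^3(r_2-R_2),
\end{equation}
where $R=(R_1,R_2)$ satisfies $\|R\|\le C\delta$. Both $w$ and $R$ are holomorphic in $r$, and real for real $r$ and $\tau$.
\end{lemma}

\begin{proof}
By \eqref{admissible}, in $C^{1,1/2}$ we have
\[
c=O(\Lambda),\quad P'=O(\Lambda\varpi),\quad P'',\,c'=O(\Lambda^2\varpi),\quad c''=O(\Lambda^3\varpi).
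\]
Also $|P|/d\le\delta^2v(1+|\log v|)\le C\Lambda$, so $e^{-P/d}=1+O(\Lambda)$.

\emph{The residual.} The matrix $\cE(G_*)$ is a linear combination of
\[
zP',\quad zc',\quad z^2P'',\quad z^2c'',\quad z^2P'^2,\quad z^2P'c',\quad z^2c'^2 .
\]
By \eqref{brane}, the coefficients are holomorphic functions of $c$ with values in $\rho^{7/8}\cC^1$, and they differ by $O(1/d)$ from their values at $d=\infty$. A term of order $i$ in the sense of Lemma \ref{lem:long} is thus $O_1(\Lambda^i\varpi)$. Replacing $z=\zeta e^{-P/d}$ by $1$ in it produces an error $O_1(\Lambda^{i+1}\varpi)$.

Since $1/d\le\Lambda^2$, the $1/d$ corrections are $O_1(\Lambda^4\varpi)$, except for the correction to the coefficient of $zP'$ at $c=0$. That one contributes $O_1(\Lambda^3\varpi)$. By parity it occurs only in the components $nX$ and $tX$, and in $tX$ it is given by Lemma \ref{lem:long}(c). Therefore
\begin{equation}\label{residual}
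\begin{gathered}
\cE^{tt}(G_*)=O_1(\Lambda^2\varpi),\qquad \cE^{XX}(G_*)=O_1(\Lambda^4\varpi),\\
\cE^{ab}(G_*)=O_1(\Lambda^3\varpi)\quad\text{for the other components.}
\end{gathered}
\end{equation}
In the same way, with remainders measured in $C^{1,1/2}$,
\begin{equation}\label{projected}
\pi\cE^{tt}(G_*)=\frac{J'}m+O(\Lambda^3\varpi),\qquad
\pi\cE^{tX}(G_*)=-\frac{\Pi'}m+O(\Lambda^4\varpi).
\end{equation}
By \eqref{forced}, $J'/m=\delta^2r_1$ and $\Pi'/m=\delta^3r_2$.

\emph{The correction.} We write
\[
\cE(G_*+w)=\cE(G_*)+Lw+\mathcal Kw+N(w),
\]
where $\mathcal K$ is linear and $N$ is at least quadratic in $(w,Dw,D^2w)$. We have $G_*-G_\circ=O_3(\Lambda)$ and $1/d\le\Lambda^2$. By \eqref{D} and Lemma \ref{lem:L}, $\mathcal K$ is then a second order operator in $(\partial_\tau,\zeta\partial_X)$, with coefficients $O(\Lambda)$ in $\cC^1$.

Furthermore, $G_*$ is within $O_3(\Lambda^2)$ of the family in Lemma \ref{lem:long}(b). That statement is an algebraic identity in $G$ and its derivatives, so it remains valid with $z\partial_X$ in place of $\partial_X$. Hence
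\begin{equation}\label{special}
\text{the coefficients of $w^{tt}$ in $(\mathcal Kw)^{XX}$ and $(\mathcal Kw)^{tX}$ are $O(\Lambda^2)$.}
\end{equation}

Since $L$ is triangular, Lemma \ref{lem:scalar} shows that $QL$ is uniformly invertible on the range of $Q$, in the spaces with weight $\Lambda^2\varpi$. For small $\delta$, the map
\[
w\mapsto-(QL)^{-1}Q\big(\cE(G_*)+\mathcal Kw+N(w)\big)
\]
is a contraction on a ball of fixed radius in $\Lambda^2\varpi\,\cX^3$. Its fixed point is holomorphic in $r$, and it is real for real data by uniqueness.

\emph{Improved bounds.} We now have $\mathcal Kw=O_1(\Lambda^3\varpi)$ and $N(w)=O_1(\Lambda^4\varpi)$. The unknown $w^{tt}$ appears only in the last row of $L$. We apply Lemma \ref{lem:scalar} to the first five rows, in order, and use \eqref{residual}. All components other than $w^{tt}$ are then $O_3(\Lambda^3\varpi)$. By \eqref{special}, it follows that $(\mathcal Kw)^{XX}$ and $(\mathcal Kw)^{tX}$ are $O_1(\Lambda^4\varpi)$. The first row then gives $w^{XX}=O_3(\Lambda^4\varpi)$.

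These bounds, the last two rows of $L$ and \eqref{piA} yield
\[
\pi(Lw+\mathcal Kw+N(w))^{tt}=O(\Lambda^3\varpi),\qquad \pi(Lw+\mathcal Kw+N(w))^{tX}=O(\Lambda^4\varpi).
\]
Adding \eqref{projected}, we obtain \eqref{bif} with $R_1=O(\delta\lambda^3\omega^\sigma)$ and $R_2=O(\delta\lambda^4\omega^\sigma)$.
\end{proof}

\subsection{The main result}
A translation in $t$, combined with a dilation of $(T,X,y)$, allows us to take $m_-=1$.

\begin{theorem}\label{main}
For every $M_0>1$ there is $V_0\in(0,1)$ with the following property. Let $d$ and $V_-$ satisfy \eqref{range}, let $m_-=1$, and let $(m_+,V_+)$ be given by \eqref{RH}. Then there are a function $P\in C^3(\R)$ with $e^{P(\pm\infty)}=m_\pm$, and a real analytic Lorentzian metric $g$ of the form \eqref{ansatz} on
\[
\mathcal M=\{(T,t,X,y):\ t>P(X)-\tfrac12\},
\]
such that:
\begin{enumerate}
\item[(i)] $g$ solves the Einstein equations \eqref{einstein}.
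\item[(ii)] As $X\to\pm\infty$, $g$ converges to the black brane \eqref{brane} with parameters $(m_\pm,V_\pm)$, with two derivatives and locally uniformly in $t$.
\item[(iii)] $D^k(G-\eta)=O(e^{-3(t-P)/4})$ for $k\le3$. In particular $z^2g$ extends to $z=0$ as a $C^3$ metric, and it induces the Minkowski metric there.
\item[(iv)] No future directed causal curve leaves $\{t\le P-\frac14\}$. Every point with $t\ge P+\frac14$ is joined to the conformal boundary by a future directed timelike curve. Thus $\mathcal M$ contains an event horizon in its interior.
\item[(v)] With $\delta=\operatorname{artanh}V_-$, we have $|P(X)-P_0(\delta X)|\le C\delta$, where $C$ depends only on $M_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $\delta\ge V_-$, condition \eqref{range} gives $\nu\le\nu_0:=M_0^{-2}$. If $V_0$ is small, then $\delta$ and $1/d\le\delta^2$ are small, and the preceding lemmas apply.

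\emph{Construction.} The map $r\mapsto R$ is holomorphic on $\|r\|<r_0$ and bounded by $C\delta$. By the Cauchy estimates it is a contraction of the ball $\|r\|\le r_0/2$ for small $\delta$. Its fixed point is real and satisfies $\|r\|\le C\delta$. So (v) follows from \eqref{close}. By Lemma \ref{lem:reduction}, $G=G_*+w$ solves $\cE(G)=0$. The four quantities in Lemma \ref{lem:gauge} are $O(\delta)$, so $\Gamma=0$ and (i) holds. The metric is Lorentzian because $G=G_\circ+O(\delta)$. Property (iii) follows from $G-\eta\in\cX^3$, since $e^{-3t/4}=z^{3d/4}$ and each derivative in $(z,X)$ costs one power of $z$.

\emph{Analyticity.} In the coordinates $(t,X)$, the equations $B=0$ and $\Gamma=0$ express $g^{ce}\partial_c\partial_eg^{ab}$ as an analytic function of $\bar g^{-1}$ and its first derivatives. Fix $X_0$, and a point $t_0$ such that $\tau_0=t_0-P(X_0)$ lies on $[\frac12,\infty)$ or on the circle $|\tau_0|=\frac12$. There $|F|\ge\frac13$. Restrict the system to $t=t_0+e^{i\vartheta}s$, with $s$ real and small and $e^{2i\vartheta}=F/|F|$ at $\tau_0$. After a constant rescaling of $X$, the principal part is $|F|\partial_s^2+\partial_X^2$ up to a small error.

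A $C^{2,1/2}$ solution of a nonlinear analytic elliptic system of second order is analytic \cite{Morrey}. So $\bar g^{-1}$ is analytic in $(s,X)$, and it extends holomorphically to a neighbourhood of $(t_0,X_0)$ in $\mathbb C^2$. For real $X$ this extension agrees with $\bar g^{-1}$, which is holomorphic in $t$. Cauchy's formula on the circle $|t-P(X_0)|=\frac12$ then gives analyticity inside the circle. Hence $g$ is real analytic on $\mathcal M$.

\emph{The end states.} In this step constants may depend on $d$ and $\delta$. The functions $P$ and $c$ have limits at $\pm\infty$, and $w=O_3(\varpi)$. So $g$ converges to a black brane at each end. At $-\infty$ the parameters are $(1,V_-)$, by Lemma \ref{lem:forced}. We must identify the parameters at $+\infty$.

For large $t$, let $\gamma$ and $K$ be the induced metric and the second fundamental form of the timelike hypersurface $\{t=\mathrm{const}\}$. By the Codazzi equation, the tensor
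\[
\Theta=K-\big(\tr K-1+\tfrac1d\big)\gamma
\]
is divergence free. For $\mu\in\{T,X\}$ this says
\[
\partial_X\big(|\det\gamma|^{1/2}\,\Theta^X_\mu\big)=\tfrac12|\det\gamma|^{1/2}\,\Theta^{ab}\partial_\mu\gamma_{ab}.
\]
The tensor $\Theta$ vanishes for $G=\eta$, so its mixed components are $O(e^{-3t/4})$. Also $|\det\gamma|^{1/2}=O(e^t)$ and $\partial_XG=O(z^{-1}e^{-3t/4}\varpi)$. Since $\varpi$ is integrable, the integral of the right side over $X\in\R$ is $O(e^{-t/2+t/d})$. Therefore the limit of $|\det\gamma|^{1/2}\Theta^X_\mu$ as $t\to\infty$ is the same for the two end branes.

For the static brane, $K^T_T=\sqrt F/d+\rho/(2\sqrt F)$, and the other principal curvatures equal $\sqrt F/d$. After a boost we find
\[
|\det\gamma|^{1/2}\,\Theta^X_\mu\longrightarrow-\frac m{2d}\big(\delta^X_\mu+d\,\beta^X\beta_\mu\big)\qquad(t\to\infty).
\]
Thus both quantities \eqref{fluxes} agree at the two ends. By (v), $P(+\infty)\ge2\log M_0-C\delta>0$, so the two states are different. Hence the downstream state is \eqref{RH}, and (ii) holds.

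\emph{The horizon.} We have $G^{TT}=-1-\rho+O(\delta)<0$, so $T$ is a time function, which fixes the time orientation. Moreover $|\nabla\tau|^2=F+O(\delta)$ and $\langle\nabla T,\nabla\tau\rangle=z(\rho+O(\delta))$. For $\tau\le-\frac14$, the vector $\nabla\tau$ is therefore timelike and future directed, and $\tau$ decreases along future directed causal curves. For $\tau\ge\frac14$, we have $|z\partial_T|^2=-F+O(\delta)\le-\frac15$. So $\partial_t+Cz\,\partial_T$ is timelike there for large $C$. Its integral curves reach $z=0$ at a finite value of $T$. This proves (iv).
\end{proof}

In terms of the strength of the shock, the theorem has the following consequence.

\begin{corollary}
For every $M>1$, the Lax shock with Mach number $M$ has a profile for all sufficiently large $d$. There is also an absolute constant $V_0>0$ such that, for each $V\in(0,V_0]$, the Lax shock with upstream velocity $V$ has a profile for all $d\ge1+4/V^2$. Its compression ratio is at least $(d-1)V^2$.
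\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $M_0=M$ for the first statement, and with $M_0=2$ for the second.
\end{proof}

\begin{remark}
The constant $V_0$ is not explicit, because Lemma \ref{lem:scalar} is proved by compactness. The theorem does not cover low dimensions, such as the case $d=4$ of \cite{KKM1}, nor upstream velocities close to the speed of light. We make no claim about uniqueness or dynamical stability of the profiles.
\end{remark}

\end{document}
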